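\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\EMD}{EMD}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\Block}{Block}
\DeclareMathOperator{\Stream}{Stream}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\near}{\mathrm{near}}
\newcommand{\far}{\mathrm{far}}

\title{Streaming Earth Mover's Distance Needs Nearly Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

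\begin{document}
\maketitle

\begin{abstract}
Earth Mover's Distance (EMD) is one of the original benchmark problems of geometric streaming.
We prove that in high dimension it has \emph{no constant-factor approximation in truly sublinear space}.
For all fixed $p\ge1$ and $\delta>0$, an algorithm that makes $O(1)$ passes and estimates the EMD of two $n$-point multisets in $\ell_p$ within a factor $(\log\log n)^{1/(3p)}$ needs $n^{1-\delta}$ bits.
The stream is insertion-only and the metric is public: it is the hypercube of dimension $\log n$, where $O(n)$ bits store the whole input.
Earlier lower bounds for large approximation factors were logarithmic.
The result separates high-dimensional EMD from planar EMD, minimum spanning tree and facility location, which all have constant-factor approximations with an arbitrarily small exponent in the space bound.

The proof transfers a lower bound for local distributed algorithms to geometric streams.
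We embed random covers of two locally isomorphic graphs into the hypercube.
We then show that a multi-pass algorithm is approximated by a sum of terms, each of which sees only a few balls of the underlying graph.
\end{abstract}

\section{Introduction}

Earth Mover's Distance is a standard way to compare two data sets in a metric space, and it has been studied in the geometric streaming model since the model was introduced~\cite{Ind04}.
The input is a multiset $A$ of red points and a multiset $B$ of equally many blue points, and the objective is
\[
  \EMD(A,B):=\min_{\text{bijection }\phi:A\to B}\ \sum_{a\in A}\dist(a,\phi(a)).
\]
A streaming algorithm reads the colored points one at a time and must estimate this value in small space.

Much recent work asks which streaming problems remain tractable without low-dimensional structure.
Jiang, Peng and Wang~\cite{JPW25}, building on~\cite{CJK23}, show that Max-Cut has a $(1+\epsilon)$-approximation in polylogarithmic space in every metric, as long as points are only inserted.
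Their matching hardness result needs both deletions and a metric that is hidden behind an oracle, and they ask for lower bounds when the metric is public.
For other central problems the known algorithms follow a common pattern: for every $\epsilon>0$, a constant-factor approximation is possible with exponent $\epsilon$ in the space bound.
This holds for minimum spanning tree~\cite{CCJLW23} and facility location~\cite{CFJKVY22} in high dimension, with space $n^\epsilon$, and for EMD on the grid $[\Delta]^2$, with space $\Delta^\epsilon$~\cite{ADIW09}.

High-dimensional EMD has resisted this pattern.
Polylogarithmic space gives polylogarithmic approximation factors~\cite{AIK08,CJLW22}.
In the other direction, an $\alpha$-approximation on $\{0,1\}^d$ needs $\Omega(d/\alpha)$ bits~\cite{AIK08}, which is only logarithmic in the size of the space.
This leaves a basic question: can EMD be approximated within a constant factor in space $n^{\epsilon}$, or even $n^{0.99}$?

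\subsection{Our Results}

We answer the question negatively, in the following permissive model.

\begin{definition}[Public Metric Model]
The metric space and a random string of any length are available to the algorithm for free.
A $q$-pass algorithm with $s$ bits of space reads the same stream $q$ times.
After each point it updates an $s$-bit state by an arbitrary function of the state, the point and the random string.
Its output is determined by the final state and the random string.
\end{definition}

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro}
Fix $p\in[1,\infty)$, an integer $q\ge1$ and $\delta>0$, and let $n$ be sufficiently large.
Consider insertion-only streams with at most $n$ points of each color from $(\{0,1\}^{\lfloor\log_2n\rfloor},\ell_p)$.
Every $q$-pass algorithm that outputs a $(\log\log n)^{1/(3p)}$-approximation to $\EMD$ with probability $2/3$ uses at least $n^{1-\delta}$ bits of space.
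\end{theorem}

The exponent is optimal, since $O(n)$ bits record the whole input.
The bound carries over to sliding windows, dynamic streams and the distance oracle model of~\cite{JPW25}, all of which only make the task harder.

\paragraph{No Trade-off Between Space and Approximation.}
For diameter in dynamic streams, polynomial lower bounds are known whose exponent tends to $0$ as the approximation factor grows~\cite{KPSW25,PSW26}.
Bounds of that form are consistent with the pattern above.
In Theorem~\ref{thm:intro} the exponent stays arbitrarily close to $1$ for every constant factor, so EMD has no such trade-off.
A constant number of extra passes does not help either.
By contrast, two passes give a constant factor for facility location in polylogarithmic space~\cite{CFJKVY22}.
Constantly many passes give a $(1+\epsilon)$-approximation for minimum spanning tree in space $n^{\epsilon}$~\cite{CCJLW23}.

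\paragraph{Scope.}
Our streams repeat points, but this is not essential.
Scaling by $n^3$ and appending the arrival time as an extra coordinate makes all points distinct and changes the scaled cost by at most $2n^2$.
The theorem does not address the Max-Cut objective of~\cite{JPW25}.
It also leaves open the approximation factors between $\poly(\log\log n)$ and $\log n$, and the power of polylogarithmically many passes.

\subsection{Technical Overview}

\paragraph{Two Graphs That Look Alike.}
We start with two red/blue colored graphs of large girth that have the same balls of radius $\rho$.
In $F_\near$, almost every vertex is matched to a neighbor of the other color.
In $F_\far$, one union of components is mostly red and the rest is mostly blue.
Such graphs exist for every $\rho$, with degrees that grow with $\rho$.
The construction is a variant of the cluster trees of Kuhn, Moscibroda and Wattenhofer~\cite{KMW16}, presented through the degree padding of~\cite{KMNT20}.

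\paragraph{Placing a Graph in the Hypercube.}
We want adjacent vertices to be close and distant vertices to be independent.
Each edge gets a sparse random displacement.
Displacements do not cancel around cycles, so we embed the $\F_2$-homology cover of the graph, as in~\cite{AGS12,Ost12}.
Following~\cite{KN06,AIK08}, we also work modulo a linear code, which makes the sum of constantly many displacements almost exactly uniform.

The cover has many linear dependencies.
For instance, two points and their translates by the same cycle form a parallelogram.
An algorithm could use these to recognize distant points of one component, and then compare their colors.
We prevent this by translating \emph{every} component by the cycles of \emph{all} components.
The dependencies then say nothing about connectivity.
Consequently, sets of points of small ``rank'', which we call simple, have the same statistics for both graphs.

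\paragraph{Streaming Algorithms See Only Simple Sets.}
The input consists of $n^{1-O(\delta)}$ independent embedded copies of one graph.
We hide it behind constantly many blocks of random points, which a final block cancels by inserting the opposite color.
Random blocks of this kind are used to turn streaming algorithms into linear sketches~\cite{LNW14,HLY19,JLY26}.
We need no such reduction and argue directly.

The cancellation leaves a little Poisson noise for each block.
Given the memory states, adding a typical point then barely changes the likelihood of a block.
A mixed difference of the acceptance probability in several directions can be charged to a different block for each direction, so these small factors multiply.
The directions, however, may be correlated with what the algorithm has already learned.
We handle this by induction over the passes: the past depends only on simple sets, and a large independent family contains many points that are fresh with respect to any simple set.
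In the end, replacing one copy of $F_\near$ by $F_\far$ changes the acceptance probability by $o(1/n)$, and a hybrid argument finishes the proof.

\subsection{Related Work}

Small-space algorithms for EMD go back to randomized tree embeddings~\cite{Cha02,IT03,Ind04}.
In high dimension, \cite{AIK08} gives an $O(\log n\log d)$-approximation on the hypercube, and \cite{CJLW22} gives an $\tilde O(\log n)$-approximation with two passes.
The closest earlier lower bound is that of~\cite{AIK08}, which builds on the non-embeddability theorem of~\cite{KN06}.
In the plane, \cite{AKR15} rules out sketches of constant size and constant approximation.

For minimum spanning tree and facility location, $\Omega(\sqrt n)$ space is needed in one pass for factors below about $1.1$~\cite{CCJLW23,CFJKVY22}.
For Max-Cut in \emph{graph} streams, beating the trivial factor requires linear space, in one pass~\cite{KK19} and in any constant number of passes~\cite{FMW26}.
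There the edges are part of the input, whereas in our setting all distances are public.

\section{Preliminaries}

We write $[m]:=\{1,\dots,m\}$, and $\one_y$ for the unit vector at coordinate $y$.
A number $E$ is an $\alpha$-approximation to $\EMD$ if $E\le\EMD\le\alpha E$.
By Kantorovich duality, $\EMD(A,B)$ is the maximum of $\sum_{a\in A}f(a)-\sum_{b\in B}f(b)$ over $1$-Lipschitz functions $f$.
It therefore depends only on the difference $\mu$ of the two multiplicity vectors, and it is a norm of $\mu$, denoted $\|\mu\|_{\EMD}$.

For a function $\Phi$ on integer vectors, let $D_u\Phi(\nu):=\Phi(\nu+u)-\Phi(\nu)$.
These operators commute, and
\begin{equation}\label{eq:expand}
  \Phi\Big(\nu+\sum_{i\in I}u_i\Big)=\sum_{S\subseteq I}\Big(\prod_{i\in S}D_{u_i}\Big)\Phi(\nu).
\end{equation}

A \emph{signed graph} is a graph $(V,E)$ with a map $\sigma:V\to\{\pm1\}$.
Let $B(v,r)$ be the set of vertices within graph distance $r$ of $v$.
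The \emph{$r$-type} of a tuple $\bar v$ is the isomorphism class of the signed subgraph induced on $\bigcup_iB(v_i,r)$, with the entries of $\bar v$ marked.
The next lemma is a standard fact about Hanf locality~\cite{HLN99}.

\begin{lemma}\label{lem:hanf}
Let $r\ge1$. If two signed graphs have equally many vertices of each $4^tr$-type, then for every $h\le t$ they have equally many $h$-tuples of each $r$-type.
\end{lemma}
\begin{proof}
As $3r+1\le4r$, it suffices to pass from $h$-tuples at radius $3r+1$ to $(h+1)$-tuples at radius $r$.
Pair $\bar v$ with a tuple $\bar v'$ of the same $(3r+1)$-type, through an isomorphism $\phi$.
If $u$ is within distance $2r+1$ of $\bar v$, pair $(\bar v,u)$ with $(\bar v',\phi(u))$.
These tuples have the same $r$-type, and so do $u$ and $\phi(u)$.
Hence the remaining vertices $u$ of the two graphs have the same multiset of $r$-types, and we pair them accordingly.
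For such $u$, the ball $B(u,r)$ is disjoint from and not adjacent to the balls around $\bar v$, so the types of the tuples agree again.
\end{proof}

\section{Lower Bound for Multi-Pass Streams}

This section states the main theorem, defines the hard input, and reduces the theorem to a key lemma.

\begin{theorem}\label{thm:main}
Fix $p\in[1,\infty)$, $q\ge1$ and $\delta\in(0,1/10)$, and let $1\le\alpha=O((\log d)^{1/(3p)})$.
Let $d$ be sufficiently large and $N:=2^d$.
Suppose a $q$-pass algorithm outputs an $\alpha$-approximation to $\EMD$ with probability $2/3$ on all insertion-only streams with at most $N^{1+2\delta}$ points of each color from $(\{0,1\}^d,\ell_p)$.
Then it uses more than $N^{1-5\delta}$ bits.
\end{theorem}

Theorem~\ref{thm:intro} follows by taking $d=\lfloor\log_2n/(1+2\delta)\rfloor$, which gives $N^{1-5\delta}\ge n^{1-7\delta}/2$, and rescaling $\delta$.
From now on $p,q,\delta$ are constants, and asymptotic notation refers to $d\to\infty$.

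\subsection{Some Tools}

\paragraph{A Quotient of the Hypercube.}
Identify $\{0,1\}^d$ with $\F_2^d$.
Let $\gamma\in(0,1/2)$ have binary entropy $\delta$, so that a Hamming ball of radius $\gamma d$ has at most $N^\delta$ points.
Let $C^\perp$ be a maximal linear code whose nonzero words have weight more than $\gamma d$.
By maximality, the balls of radius $\gamma d$ around its words cover $\F_2^d$, so its dual satisfies $|C|\le N^\delta$.

Let $\Gamma:=\F_2^d/C$.
The distance between two cosets is the least $\ell_p$ distance between their elements, and it is at most $d^{1/p}$.
For $\mu\in\Z^\Gamma$ with coordinate sum zero, define $\mu^{\uparrow}(x):=\mu(x+C)$.
Both matchings and Lipschitz functions lift from $\Gamma$ to the cube, so
\begin{equation}\label{eq:lift}
  \|\mu^\uparrow\|_{\EMD}=|C|\cdot\|\mu\|_{\EMD}.
\end{equation}

\paragraph{Two Graphs.}
The following lemma is proved in Section~\ref{sec:graphs}.

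\begin{lemma}\label{lem:graphs}
For every integer $\rho\ge1$ and $\epsilon\in(0,1/4)$ there are signed graphs $F_\near$ and $F_\far$, with the same vertex set $V$ and signs $\sigma$, such that $\sum_v\sigma(v)=0$ and the following hold.
\begin{enumerate}
\item They have the same number of edges, at most $(\rho/\epsilon)^{O(\rho^2)}$ vertices and edges, and girth more than $2\rho+1$.
\item Every vertex has the same $\rho$-type in both graphs.
\item $F_\near$ has a matching between vertices of opposite signs that covers at least $(1-\epsilon)|V|$ vertices.
\item $F_\far$ has a union of components $X$ with $\sum_{v\in X}\sigma(v)\ge|V|/4$.
\end{enumerate}
\end{lemma}

\paragraph{Parameters.}
Define the constants $T:=\lceil6/\delta\rceil$, $t_j:=1+jT$ for $0\le j\le3q$, and $t:=t_{3q}$. Let
\begin{gather*}
  \epsilon:=\frac{\gamma}{100\alpha},\qquad \tau:=\epsilon^p,\qquad k:=\Big\lceil\frac{t}{\tau\gamma}\Big\rceil,\\
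  r_0:=k,\qquad r_j:=t_j^2\,(2t_{j-1}r_{j-1}+k),\qquad r:=r_{3q},\qquad \rho:=2r\cdot20^{t+1}.
\end{gather*}
We apply Lemma~\ref{lem:graphs} with these $\rho$ and $\epsilon$.
Both $\rho$ and $1/\epsilon$ are $O((\log d)^{1/3})$, so the graphs have size $d^{o(1)}$. In particular,
\begin{equation}\label{eq:small}
  2^{O(|V|+|E|)}=N^{o(1)}.
\end{equation}

\subsection{The Hard Input}

\paragraph{Embedding One Graph.}
Let $F=(V,E)$ be either graph.
Add a root vertex and exactly $|V|$ \emph{free edges}: one from the root to each component of $F$, and the rest as loops at the root.
A \emph{chain} is a set of edges of the enlarged graph, and chains are added modulo $2$.
The boundary $\partial c\subseteq V$ is the set of non-root vertices of odd degree in $c$.
The enlarged graph is connected, so $\partial$ is onto $\F_2^V$, and its kernel $\mathcal Z$ has dimension $|E|$.

Let $\Omega$ be the set of chains whose boundary is a single vertex, denoted $\base(c)$.
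Each vertex is the base of $2^{|E|}$ chains.
By parity, a chain $c\in\Omega$ contains the free edge of the component of $\base(c)$, and of no other component.

Give the edges independent labels $z_e\in\Gamma$.
For a free edge, $z_e$ is uniform.
For $e\in E$, it is the coset of a vector with independent coordinates, each equal to $1$ with probability $\tau$.
The \emph{position} of a chain is $z(c):=\sum_{e\in c}z_e$.
For $c\in\Omega$ and $S\subseteq\Omega$, define
\[
  u_c:=\sigma(\base(c))\,\one_{z(c)}\in\Z^\Gamma,\qquad \nu_S:=\sum_{c\in S}u_c .
\]
The random vector $\nu_\Omega$ has coordinate sum zero. We call it $\nu_\near$ or $\nu_\far$, according to $F$.
Let $\mu_\near$ and $\mu_\far$ be sums of $m:=\lfloor N^{1-3\delta}\rfloor$ independent copies of these vectors.
Each consists of $P:=m|\Omega|=N^{1-3\delta+o(1)}$ signed points. Put $\Lambda:=Pd^{1/p}$.

\begin{lemma}\label{lem:gap}
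With probability at least $0.9$, $\|\mu_\near\|_{\EMD}\le10\epsilon\Lambda$.
With probability $1-o(1)$, $\|\mu_\far\|_{\EMD}\ge\gamma\Lambda/8$.
\end{lemma}
\begin{proof}
For an edge $e=vv'$ of the matching of $F_\near$, the map $c\mapsto c+\{e\}$ pairs the chains with base $v$ with those with base $v'$.
Paired points have opposite signs and differ by $z_e$, so their expected distance is at most $(\tau d)^{1/p}=\epsilon d^{1/p}$.
At most $\epsilon P$ points remain, and we pair them arbitrarily.
The expected cost is at most $\epsilon\Lambda$, and Markov's inequality gives the first claim.

For $\mu_\far$, call a point an $X$-point if its base is in $X$, and let $\mathcal X$ be the set of their positions.
The function $f(y):=\max\{0,(\gamma d)^{1/p}-\dist(y,\mathcal X)\}$ is $1$-Lipschitz.
It equals $(\gamma d)^{1/p}$ on the $X$-points, whose signs sum to at least $P/4$.
The difference between an $X$-point and a point that is not an $X$-point involves a free edge, so it is uniform in $\Gamma$.
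Hence each of the latter points has $f\neq0$ with probability at most $P\cdot N^\delta/|\Gamma|\le N^{-\delta+o(1)}$.
With probability $1-o(1)$ this happens for at most $P/8$ of them, and then $\|\mu_\far\|_{\EMD}\ge(P/8)(\gamma d)^{1/p}\ge\gamma\Lambda/8$.
\end{proof}

\paragraph{The Data Stream.}
For $x\in\Z^\Gamma$, let $\bar x:=x-(\sum_yx(y))\one_0$, which has coordinate sum zero.
Let $\Block(x)$ list the positive part of $\bar x^\uparrow$ as red points and its negative part as blue points, in a fixed order. Set
\[
  L:=4t,\qquad \theta:=N^{-\delta/2},\qquad \ell:=\frac{\epsilon m}{4L},\qquad \kappa:=\frac{\ell}{|\Gamma|}.
\]
For each $i\in[L]$, independently draw
\begin{itemize}
\item a \emph{mask} $x_i\in\Z^\Gamma$, with probability mass function $g(x)\propto e^{-\theta^2\|x\|_1}$;
\item \emph{noise} vectors $\eta_i^+,\eta_i^-\in\Z_{\ge0}^\Gamma$, with independent Poisson coordinates of mean $\kappa$.
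\end{itemize}
Let $\xi_i:=x_i+\eta_i^+-\eta_i^-$. For any $\nu\in\Z^\Gamma$, define the random insertion-only stream
\[
  \Stream(\nu):=\Block(x_1),\ \dots,\ \Block(x_L),\ \Block\Big(\nu-\sum_{i}\xi_i\Big).
\]
Its red-minus-blue vector is $(\bar\nu-\bar\eta)^\uparrow$, where $\eta:=\sum_i(\eta_i^+-\eta_i^-)$.

\subsection{Proof of Theorem~\ref{thm:main}}

Our key lemma says that a small-space algorithm cannot notice the exchange of a single graph, even to inverse-polynomial accuracy.

\begin{lemma}\label{lem:key}
Consider a deterministic $q$-pass algorithm with $s\le N^{1-5\delta}$ bits, and let $\Phi(\nu)$ be the probability that it accepts $\Stream(\nu)$.
Then, uniformly over $\nu_0\in\Z^\Gamma$,
\[
  \big|\E\,\Phi(\nu_0+\nu_\near)-\E\,\Phi(\nu_0+\nu_\far)\big|\le N^{-3+o(1)} .
\]
\end{lemma}

We prove the lemma in Section~\ref{sec:key}. First we show that it implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
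Suppose the algorithm uses at most $N^{1-5\delta}$ bits. Extend its transitions arbitrarily to streams that are too long.
Run it on $\Stream(\mu)$ for $\mu\in\{\mu_\near,\mu_\far\}$, and accept if the estimate is at most $11\epsilon\Lambda|C|$.

Each mask coordinate has expected absolute value $O(\theta^{-2})$.
So the expected stream length is $O(|C|(|\Gamma|\theta^{-2}+P))=O(N^{1+\delta})$, and the stream is a legal input with probability $1-o(1)$.
The number of noise points is Poisson with mean $\epsilon m/2$.
With probability $1-o(1)$ it is at most $\epsilon m$, and then $\|\bar\eta\|_{\EMD}\le\epsilon\Lambda$.

Now apply Lemma~\ref{lem:gap} and~\eqref{eq:lift}.
For $\mu_\near$, the EMD is at most $11\epsilon\Lambda|C|$ with probability $0.9-o(1)$, so we accept with probability at least $0.6-o(1)$.
For $\mu_\far$, the EMD is at least $(\gamma/8-\epsilon)\Lambda|C|\ge11.5\,\alpha\epsilon\Lambda|C|$ with probability $1-o(1)$, so we accept with probability at most $1/3+o(1)$.
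Hence some fixed random string gives a deterministic algorithm with
\[
  \E\,\Phi(\mu_\near)-\E\,\Phi(\mu_\far)\ge1/4 .
\]
On the other hand, exchange the $m$ copies one at a time, and apply Lemma~\ref{lem:key} with $\nu_0$ equal to the sum of the other copies.
The difference is then at most $mN^{-3+o(1)}=o(1)$, a contradiction.
\end{proof}

\section{Proof of Key Lemma~\ref{lem:key}}\label{sec:key}

This section defines simple sets, approximates $\Phi$ by a sum over simple sets, and shows that this sum is nearly the same for the two graphs.

\subsection{Simple Sets}

The following lemma is our source of independence.

\begin{lemma}\label{lem:mix}
Let $H\subseteq E$, and let $b_1,\dots,b_{h'},c_1,\dots,c_h$ be at most $t$ chains.
Suppose that every sum of them involving some $c_i$ contains a free edge or at least $k$ edges of $E\setminus H$.
Condition on any labels of $H$.
Then replacing $z(c_1),\dots,z(c_h)$ by independent uniform elements of $\Gamma$ changes the joint law of all the positions by at most $N^{-3}$ in total variation.
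\end{lemma}
\begin{proof}
A character of $\Gamma^{h'+h}$ attaches a word of $C^\perp$ to each chain.
If the words attached to the $c_i$ are all zero, the two laws have the same Fourier coefficient.
Otherwise the modified law has coefficient zero.

In that case, let $w_e$ be the sum of the words of the chains containing $e$.
The original coefficient has absolute value $\prod_{e\notin H}|\E(-1)^{\langle w_e,z_e\rangle}|$.
Pick a coordinate in which the word of some $c_i$ is $1$, and add up all chains whose words are $1$ there.
Every edge of this sum has $w_e\neq0$.
A free edge with $w_e\ne0$ contributes the factor $0$.
An edge of $E\setminus H$ with $w_e\ne0$ contributes at most $(1-2\tau)^{\gamma d}\le N^{-2\tau\gamma}$.
So the coefficient is at most $N^{-2\tau\gamma k}\le N^{-2t}$.
Summing over at most $N^t$ characters proves the lemma.
\end{proof}

Let $\len(c)$ be the number of edges of $c$ if it has no free edge, and $\infty$ otherwise. This function is subadditive.

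\begin{definition}
A family of chains is \emph{$r'$-independent} if every nonempty sum of its members has $\len>r'$.
For $0\le j\le3q$, let $\cS_j$ consist of the sets $S\subseteq\Omega$ that contain no $r_j$-independent subset of size $t_j$.
We call these sets \emph{simple}.
\end{definition}

The family $\cS_j$ is closed under taking subsets. Since $t_0=1$ and every chain in $\Omega$ has a free edge, $\cS_0=\{\emptyset\}$.

\begin{lemma}\label{lem:simple}
Every $S\in\cS_j$ has fewer than $t_j$ elements $b_1,b_2,\dots$ with the following property.
Let $H$ be the set of edges that lie inside one of the balls $B(\base(b_i),r_j)$.
Each $c\in S$ has its base in one of these balls, and it is the sum of some of the $b_i$ and a subset of $H$ with at most $r_j$ edges.
Moreover, $|S|\le2^t|V|$ and $|\cS_j|=N^{o(1)}$.
\end{lemma}
\begin{proof}
Take a maximal $r_j$-independent subset $\{b_i\}$ of $S$.
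For each $c\in S$ there is a set $J$ such that $c':=c+\sum_{i\in J}b_i$ has $\len(c')\le r_j$.
By the girth bound, $c'$ is a forest.
Its leaves lie among $\base(c)$ and the $\base(b_i)$.
Each of its trees has at least two leaves, so it contains some $\base(b_i)$ and lies inside the corresponding ball.
The vertex $\base(c)$ either belongs to $\partial c'$ or equals some $\base(b_i)$, so it is in a ball too.

Two chains of length at most $r_j$ with the same boundary are equal, again by the girth bound.
Hence, given the $b_i$, the chain $c$ is determined by $J$ and $\base(c)$.
This gives $|S|\le2^t|V|$ and $|\cS_j|\le(|\Omega|+1)^t\,2^{2^t|V|}$, which is $N^{o(1)}$ by~\eqref{eq:small}.
\end{proof}

\begin{lemma}[Fresh Points]\label{lem:fresh}
Let $j\ge1$ and $S\in\cS_{j-1}$, and let $c_1,\dots,c_{t_j}\in\Omega$ be $r_j$-independent.
There are $T$ of these chains whose positions are independent, uniform, and independent of the positions of $S$, up to an error of $N^{-3}$ in total variation.
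\end{lemma}
\begin{proof}
Take $b_i$ and $H$ from Lemma~\ref{lem:simple}.
The positions of $S$ are determined by the $z(b_i)$ and the labels of $H$.
Put $h:=2t_{j-1}r_{j-1}+k$, so that $r_j=t_j^2h$.

Greedily choose up to $T$ of the $c_i$, each at $\len$-distance more than $t_jh$ from the span of the $b_i$ and the earlier choices.
Suppose the process stops early.
Then all $t_j$ chains $c_i$ are within distance $t_jh$ of a space of dimension less than $t_{j-1}+T=t_j$.
Their nearest elements in that space are linearly dependent.
So some nonempty sum of the $c_i$ has $\len\le t_j^2h$, a contradiction.

Now let $c$ be a sum of $b_i$'s and chosen chains that involves a chosen chain.
Considering the last one involved gives $\len(c)>t_jh$, and also $|\partial c|\le t_j$.
Suppose $c$ has no free edge.
Then it contains a cycle, or it is a forest that splits into at most $t_j$ paths.
Either way it contains a path with $h\le\rho$ edges.
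By the girth bound this is a shortest path, so it has at most $2r_{j-1}$ edges inside each ball.
Thus at least $k$ of its edges are outside $H$, and Lemma~\ref{lem:mix} applies.
\end{proof}

\subsection{The Algorithm Sees Only Simple Sets}

Write $D_S:=\prod_{c\in S}D_{u_c}$. Our goal here is the following approximation.

\begin{lemma}\label{lem:approx}
For either graph,
$\ \E\,\Phi(\nu_0+\nu_\Omega)=\sum_{S\in\cS_{3q}}\E\,D_S\Phi(\nu_0)\pm N^{-3+o(1)}$.
\end{lemma}

\paragraph{Transcripts.}
Cut each pass into three \emph{steps}: the first $2t$ blocks, the next $2t$ blocks, and the final block.
Let $\Pi_j$ list the memory states at the ends of all blocks read during the first $j$ steps.
It has at most $q(L+1)s\le\theta^2\ell$ bits, because $\theta^2\ell=N^{1-4\delta-o(1)}$.

For a value $\pi$ of $\Pi_j$ and $i\in[L]$, let $A_i^\pi$ be the set of vectors $x$ for which $\Block(x)$ produces all the transitions that $\pi$ records for block $i$.
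Define $A_0^\pi$ in the same way for the final block.
We consider only those $\pi$ for which all these sets are nonempty. Let
\[
  f_i^\pi(\xi):=\Pr[x_i\in A_i^\pi,\ \xi_i=\xi]\qquad(\xi\in\Z^\Gamma).
\]
This is positive for every $\xi$, since the noise has full support.
On $\Stream(\nu)$, the probability of observing $\pi$ together with given values $\xi_1,\dots,\xi_L$ is
\begin{equation}\label{eq:rect}
  \mathbb I\Big[\nu-\sum_i\xi_i\in A_0^\pi\Big]\prod_{i=1}^Lf_i^\pi(\xi_i).
\end{equation}
Define the \emph{sensitivity} of block $i$ at $y\in\Gamma$ by
\[
  a_i^\pi(\xi,y):=\min\Big\{1,\ \sum_{\pm}\Big|\frac{f_i^\pi(\xi\pm\one_y)}{f_i^\pi(\xi)}-1\Big|\Big\}.
\]
For $u=\pm\one_y$ we have
\begin{equation}\label{eq:diff}
  |f_i^\pi(\xi+u)-f_i^\pi(\xi)|\le a_i^\pi(\xi,y)\,f_i^\pi(\xi)+a_i^\pi(\xi+u,y)\,f_i^\pi(\xi+u).
\end{equation}
Indeed, the term with the larger value of $f_i^\pi$ already bounds the left side.

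\begin{lemma}\label{lem:sens}
Fix any $\nu$ and $j$. With probability at least $1-N^{-3}$ over $\Stream(\nu)$, every $i\in[L]$ satisfies $\E_{y}\,a_i^{\Pi_j}(\xi_i,y)\le13\theta$, where $y$ is uniform in $\Gamma$.
\end{lemma}
\begin{proof}
Let $f$ be the probability mass function of $\xi_i$, so that $f_i^\pi\le f$.
By~\eqref{eq:rect}, the probability that $f_i^{\Pi_j}(\xi_i)<e^{-\theta^2\ell}f(\xi_i)$ for some $i$ is at most $2^{\theta^2\ell}e^{-\theta^2\ell}\le N^{-3}$.
So fix $i,\pi,\xi$ with $f_i^\pi(\xi)\ge e^{-\theta^2\ell}f(\xi)$.

Drop the index $i$ from the noise, and let $Y:=\|\eta^+\|_1+\|\eta^-\|_1$, which has mean $2\ell$.
Let $\E'$ denote expectation over the noise conditioned on $x_i\in A_i^\pi$ and $\xi_i=\xi$.
The ratio $g(\xi-\eta^++\eta^-)/g(\xi)$ lies between $e^{-\theta^2Y}$ and $e^{\theta^2Y}$.
Jensen's inequality then gives $f(\xi)\ge g(\xi)e^{-2\theta^2\ell}$.
Hence the conditional law of the noise has density at most $e^{3\theta^2\ell+\theta^2Y}$ with respect to its Poisson law.

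A Poisson variable $W$ of mean $\kappa$ satisfies $\E[W\varphi(W)]=\kappa\,\E\varphi(W+1)$ for bounded $\varphi$. Therefore
\[
  \E'\eta^{\pm}(y)=\kappa\,f_i^\pi(\xi\mp\one_y)/f_i^\pi(\xi).
\]
Let $\omega_{y,\pm}\in\{1,-1\}$ be the sign of $\E'\eta^\pm(y)-\kappa$, and let $Z:=\sum_{y,\pm}\omega_{y,\pm}(\eta^\pm(y)-\kappa)$.
Since $\kappa|\Gamma|=\ell$, we get $\ell\cdot\E_y\,a_i^\pi(\xi,y)\le\E'Z$. Finally,
\begin{align*}
  \theta\,\E'Z\le\ln\E'e^{\theta Z}
  &\le3\theta^2\ell+\ln\E\,e^{\theta Z+\theta^2Y}\\
  &=3\theta^2\ell+\sum_{y,\pm}\kappa\big(e^{\theta\omega_{y,\pm}+\theta^2}-1-\theta\omega_{y,\pm}\big)\le13\theta^2\ell,
\end{align*}
where each of the $2|\Gamma|$ brackets is at most $\theta^2+(2\theta)^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
For $I\subseteq[L]$, let $Q_{j,I}(\nu)$ be the law of $(\Pi_j,(\xi_i)_{i\in I})$ on $\Stream(\nu_0+\nu)$, viewed as a vector in $\ell_1$.
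We prove two statements by induction on $j$, for all $I$ with $|I|\le t$. Expectations are over the edge labels.
\begin{itemize}
\item[(A$_j$)] If $S\subseteq\Omega$ is $r_j$-independent of size $t_j$, and $\Omega'\subseteq\Omega\setminus S$, then
$\E\|D_SQ_{j,I}(\nu_{\Omega'})\|_1\le N^{-3+o(1)}$.
\item[(B$_j$)] For every $\Omega'\subseteq\Omega$,
\[
  \E\Big\|Q_{j,I}(\nu_{\Omega'})-\sum_{S\in\cS_j,\ S\subseteq\Omega'}D_SQ_{j,I}(0)\Big\|_1\le N^{-3+o(1)} .
\]
\end{itemize}
Statement (A$_0$) holds because $Q_{0,I}$ is constant.
The lemma follows from (B$_{3q}$) with $I=\emptyset$ and $\Omega'=\Omega$, by summing over the accepting transcripts.

\subparagraph{(A$_j$) implies (B$_j$).}
Order $\Omega$ arbitrarily, and expand $Q_{j,I}(\nu_{\Omega'})$ by~\eqref{eq:expand}.
Group the subsets of $\Omega'$ that are not in $\cS_j$ by their shortest initial segment $S$ that is not in $\cS_j$.
By~\eqref{eq:expand} again, the group of $S$ sums to $D_SQ_{j,I}(\nu_{\Omega''})$, where $\Omega''$ is the part of $\Omega'$ after the last element of $S$.

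Each such $S$ is a simple set plus one element. So there are $N^{o(1)}$ groups, and $2^{|S|}=N^{o(1)}$.
Also, $S$ contains an $r_j$-independent subset of size $t_j$.
Expanding the other differences writes the group as a signed sum of at most $2^{|S|}$ terms, each bounded by (A$_j$).

\subparagraph{(B$_{j-1}$) implies (A$_j$).}
Choose a set $I'$ of $t_j$ mask blocks that are not read in step $j$ and are not in $I$.
This is possible because step $j$ skips at least $2t$ mask blocks.
Index the elements of $S$ as $(c_i)_{i\in I'}$, and write $u_i:=u_{c_i}$ and $y_i:=z(c_i)$.

To obtain $Q_{j,I}$, we sum~\eqref{eq:rect} over all $\xi_i$ with $i\notin I$.
For $i\in I'$, substituting $\xi_i+u_i$ for $\xi_i$ shows that shifting the input by $u_i$ has the same effect as replacing $f_i^\pi(\xi_i)$ by $f_i^\pi(\xi_i+u_i)$.
So $D_S$ replaces each such factor by $f_i^\pi(\xi_i+u_i)-f_i^\pi(\xi_i)$.

These factors depend only on the first $j-1$ steps of $\pi$, since their blocks are not read in step $j$.
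Summing the remaining factors over all outcomes of step $j$ gives the corresponding factors for $\Pi_{j-1}$.
With $\pi$ now ranging over the values of $\Pi_{j-1}$, and $\nu:=\nu_0+\nu_{\Omega'}$, we obtain
\[
  \|D_SQ_{j,I}(\nu_{\Omega'})\|_1\le\sum_{\pi,\xi_1,\dots,\xi_L}\mathbb I\Big[\nu-\sum_i\xi_i\in A_0^\pi\Big]\prod_{i\in I'}\big|f_i^\pi(\xi_i+u_i)-f_i^\pi(\xi_i)\big|\prod_{i\notin I'}f_i^\pi(\xi_i).
\]
Apply~\eqref{eq:diff}, expand the product, and undo the substitutions. This gives
\begin{equation}\label{eq:charge}
  \|D_SQ_{j,I}(\nu_{\Omega'})\|_1\le\sum_{S'\subseteq S}\big\langle Q_{j-1,I'}(\nu_{\Omega'\cup S'}),\Psi\big\rangle,
  \qquad\Psi\big(\pi,(\xi_i)_{i\in I'}\big):=\prod_{i\in I'}a_i^\pi(\xi_i,y_i).
\end{equation}

By (B$_{j-1}$), each $Q_{j-1,I'}(\nu_{\Omega'\cup S'})$ is within expected $\ell_1$ distance $N^{-3+o(1)}$ of a linear combination of the vectors $Q_{j-1,I'}(\nu_{S''})$ with $S''\in\cS_{j-1}$.
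The coefficients are deterministic, and their absolute values sum to $N^{o(1)}$.
As $0\le\Psi\le1$, it suffices to bound $\E\langle Q_{j-1,I'}(\nu_{S''}),\Psi\rangle$ for one such $S''$.

Keep only the $T$ factors of $\Psi$ that Lemma~\ref{lem:fresh} provides for $S''$; this can only increase $\Psi$.
At a cost of $N^{-3}$, their points $y_i$ become uniform and independent of each other and of $\nu_{S''}$.
Averaging over these points and applying Lemma~\ref{lem:sens} to the input $\nu_0+\nu_{S''}$, we get
\[
  \E\langle Q_{j-1,I'}(\nu_{S''}),\Psi\rangle\le2N^{-3}+(13\theta)^T=O(N^{-3}).
\]
Together with~\eqref{eq:charge}, this proves (A$_j$).
The induction has constantly many stages, so the factors $N^{o(1)}$ remain $N^{o(1)}$.
\end{proof}

\subsection{Simple Sets Do Not Distinguish the Graphs}

Lemma~\ref{lem:key} follows from Lemma~\ref{lem:approx} and the next lemma.

\begin{lemma}\label{lem:match}
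The values of $\sum_{S\in\cS_{3q}}\E\,D_S\Phi(\nu_0)$ for $F_\near$ and $F_\far$ differ by at most $N^{-3+o(1)}$.
\end{lemma}
\begin{proof}
The empty set contributes $\Phi(\nu_0)$ to both sums.
We group the other sets by a few well-separated balls that contain their bases.

\paragraph{Frames.}
A \emph{frame} is a radius $R\in\{2r\cdot5^i:0\le i\le t\}$ together with centers $\bar v=(v_1,\dots,v_h)$, $1\le h<t$, at pairwise distances more than $4R$.
It is a \emph{frame of $S$} if all its centers belong to $\base(S)$ and $\base(S)\subseteq\bigcup_iB(v_i,R)$.

Every nonempty $S\in\cS_{3q}$ has a frame.
Start from the centers in Lemma~\ref{lem:simple} and $R=2r$.
While two centers are within distance $4R$, drop one of them and multiply $R$ by $5$.

Let $n_S\ge1$ be the number of frames of $S$. The sum over nonempty sets equals
\begin{equation}\label{eq:frames}
  \sum_{(R,\bar v)}\ \sum_{\substack{S\in\cS_{3q}\\ (R,\bar v)\text{ is a frame of }S}}\frac{\E\,D_S\Phi(\nu_0)}{n_S}.
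\end{equation}

\paragraph{Coordinates Within a Frame.}
Fix a frame. Each ball $B(v_i,R)$ induces a tree; let $H$ be the set of edges of these trees.
For $v\in B(v_i,R)$, let $P_v\subseteq H$ be the path from $v_i$ to $v$.
Choose $b_i\in\Omega$ with base $v_i$, and a linear isomorphism $\psi:\F_2^{|E|}\to\mathcal Z$. Define the linear map
\[
  \chi(\lambda,w):=\sum_i\lambda_ib_i+\psi(w),\qquad(\lambda,w)\in\F_2^h\times\F_2^{|E|}.
\]
Every $c\in\Omega$ with base $v\in B(v_i,R)$ can be written uniquely as $P_v+\chi(\one_i,w)$.
Call $(v,w)$ the \emph{code} of $c$, and $(\one_i,w)$ its \emph{linear part}.
All pairs $(v,w)$ occur as codes. We claim:
\begin{equation}\label{eq:outside}
  \text{if }(\lambda,w)\ne0,\text{ then }\chi(\lambda,w)\text{ has a free edge or at least $R$ edges outside }H.
\end{equation}
The chain is nonzero, and its boundary consists of centers.
If it has no free edge, it therefore contains a cycle or a path between two centers.
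If this cycle or path meets none of the balls, it is a cycle with more than $\rho\ge R$ edges, all outside $H$.
Otherwise it meets some $B(v_i,R)$.
It must leave $B(v_i,2R)$, which induces a tree and contains no other center.
So it has an edge from distance $j-1$ to distance $j$ from $v_i$ for each $R<j\le2R$.
None of these $R$ edges is in $H$, which proves~\eqref{eq:outside}.

Since $R>r$, a sum of such chains $c$ has $\len\le r$ exactly when their linear parts sum to zero and their paths $P_v$ sum to a set of at most $r$ edges.
This has two consequences.
First, membership in $\cS_{3q}$ is determined by the codes and the trees.
Second, by Lemma~\ref{lem:simple}, the linear parts of a set $S\in\cS_{3q}$ span a space of dimension less than $t$.

\paragraph{Idealizing the Positions.}
The position of $c$ is $z(P_v)+z(\chi(\one_i,w))$.
Given $S$, apply Lemma~\ref{lem:mix} to the $\chi$-images of a basis for the span of its linear parts.
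The hypothesis holds by~\eqref{eq:outside}, as $R\ge k$.
So on this span we may replace $z\circ\chi$ by a uniformly random linear map into $\Gamma$, independent of the labels of $H$.
This changes $\E\,D_S\Phi(\nu_0)$ by at most $2^{|S|+1}N^{-3}$, and it changes~\eqref{eq:frames} by $N^{-3+o(1)}$ in total.

After the replacement, each expectation depends only on the signed trees and the codes.
The number $n_S$ is determined by the distances between bases up to $4\cdot2r\cdot5^t$.
All paths of that length from the bases stay within distance $R^*:=2r\cdot5^{t+1}$ of $\bar v$.
So the inner sum in~\eqref{eq:frames} becomes a function of $R$ and the $R^*$-type of $\bar v$.
It is the same function for both graphs, because they have the same number $|E|$ of edges.
Whether $(R,\bar v)$ is a frame is also determined by this type.

Finally, $4^tR^*\le\rho$. By Lemmas~\ref{lem:hanf} and~\ref{lem:graphs}, the two graphs have equally many $h$-tuples of each $R^*$-type.
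The two idealized sums are therefore equal.
\end{proof}

\section{Proof of Lemma~\ref{lem:graphs}: Two Graphs That Look Alike}\label{sec:graphs}

This section first builds two uncolored graphs with the same local unfoldings, and then lifts them to signed graphs of large girth.
Let $K:=\rho+1$, and let $M$ be the least even integer that is at least $K/\epsilon$.

\paragraph{Degree Padding.}
We define graphs $G_0,\dots,G_K$ in which every vertex has a \emph{level} and an \emph{address}.
The graph $G_0$ is a single vertex, of level $0$ and with the empty address.
To form $G_i$, take $M^i$ disjoint copies of $G_{i-1}$.
For each vertex $v$ of $G_{i-1}$, add $M^{i-1}-\deg(v)$ new vertices, and join each of them to all $M^i$ copies of $v$.
The new vertices have level $i$, and their address is $i$ followed by the address of $v$.
By induction, in $G_i$ the vertices of level $i$ have degree $M^i$ and all others have degree $M^{i-1}$.

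Let $G:=G_K$. It is bipartite, with all level-$0$ vertices on one side.
Each stage adds at most a $1/M$ fraction of new vertices.
So the $M^{K(K+1)/2}$ vertices of level $0$ form at least a $(1+1/M)^{-K}\ge1-\epsilon$ fraction of $G$.

The edges among levels $0$ and $1$ form disjoint stars with $M$ leaves.
Let $G'$ be obtained by replacing these edges with a perfect matching on level $0$ and disjoint copies of $K_{M,M}$ on level $1$.
This is possible because $2M$ divides the size of both levels, and it preserves all degrees.

\paragraph{Local Equivalence.}
The \emph{$h$-address} of a vertex consists of the entries of its address that exceed $h$.
We claim that for $2\le h\le K$, the $(h-1)$-address of $v$ determines the multiset of $h$-addresses of its neighbors, by the same rule in $G$ and $G'$.
Put $m_i:=M^{i-1}-M^{i-2}$.
\begin{itemize}
\item If the $(h-1)$-address is empty, then $v$ has level less than $h$.
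It has $M^{h-1}$ neighbors of level at most $h$, all with the empty $h$-address.
For each $h<i\le K$, it has $m_i$ neighbors of level $i$, all with $h$-address $(i)$.
\item Otherwise its first entry is the level $i\ge h$ of $v$.
Then $v$ has $M^i$ neighbors of lower level, whose address is that of $v$ without its first entry.
It has no neighbor of level $i$ or $i+1$.
For each $i+2\le i'\le K$, it has $m_{i'}$ neighbors whose address is $i'$ followed by the address of $v$.
\end{itemize}
This proves the claim.

It follows that, for every $v$, the trees of non-backtracking walks of length at most $\rho$ from $v$ in $G$ and in $G'$ are isomorphic.
To see this, we match walks of length $j$ so that their endpoints have the same $(j+1)$-address.
For $j<\rho$, the claim shows that matched endpoints have the same multiset of $(j+2)$-addresses among their neighbors.
If $j\ge1$, their predecessors on the walks have the same $j$-address, and hence the same $(j+2)$-address.
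After removing the predecessors, we can match the remaining neighbors.

\paragraph{Girth and Signs.}
By the theorem of Erd\H{o}s and Sachs~\cite{ES63}, for $\Delta,g\ge3$ there is a $\Delta$-regular graph of girth at least $g$ on $\Delta^{O(g)}$ vertices.
Taking a bipartite double cover gives a $2M^K$-regular bipartite graph $U$ of girth more than $2\rho+1$ on $M^{O(\rho^2)}$ vertices.
Color its edges properly with $2M^K$ colors, so that every vertex sees each color once.
Greedily color the edges of $G$ and of $G'$ properly with the same colors.

Let $V:=V(G)\times V(U)$, and let $\sigma(v,x)\in\{\pm1\}$ indicate the side of $x$ in $U$.
The two sides have equal size, so the signs sum to zero.
In $F_\far$, join $(v,x)$ to $(v',x')$ if $vv'\in E(G)$ and $xx'\in E(U)$ have the same color.
Define $F_\near$ in the same way from $G'$.
These graphs are covers of $G$ and $G'$, and adjacent vertices have opposite signs.
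We now check the four properties.
\begin{enumerate}
\item The two graphs have the same degrees and size $M^{O(\rho^2)}$.
A cycle projects to a non-backtracking closed walk in $U$, so their girth exceeds $2\rho+1$.
\item The ball of radius $\rho$ around $(v,x)$ is the tree of non-backtracking walks from $v$, with signs alternating from $\sigma(v,x)$.
This signed tree is the same in both graphs.
\item The perfect matching on level $0$ of $G'$ lifts to the required matching of $F_\near$.
\item Let $\beta(v)\in\{\pm1\}$ indicate the side of $v$ in $G$, with $\beta=+1$ on level $0$.
The product $\beta(v)\sigma(v,x)$ is constant along the edges of $F_\far$, so the set $X$ on which it equals $+1$ is a union of components. Moreover,
\[
  \sum_{(v,x)\in X}\sigma(v,x)=\frac{|V(U)|}{2}\sum_{v\in V(G)}\beta(v)\ge\frac{(1-2\epsilon)|V|}{2}\ge\frac{|V|}{4}.
\]
\end{enumerate}
This proves Lemma~\ref{lem:graphs}.\qed

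\end{document}
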